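\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,esint}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbf R}}
\newcommand{\C}{{\mathbf C}}
\newcommand{\Z}{{\mathbf Z}}
\newcommand{\E}{{\mathcal E}}
\newcommand{\mA}{{\mathcal A}}
\newcommand{\mC}{{\mathcal C}}
\newcommand{\mK}{{\mathcal K}}
\newcommand{\mL}{{\mathcal L}}
\newcommand{\mM}{{\mathcal M}}
\newcommand{\mR}{{\mathcal R}}
\newcommand{\mT}{{\mathcal T}}
\newcommand{\sN}{{\mathsf N}}
\newcommand{\sS}{{\mathsf S}}
\newcommand{\tN}{\widetilde N_*}
\newcommand{\pd}{\partial}
\newcommand{\ta}{{\scriptscriptstyle\parallel}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\divv}{div}
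\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\title[Square functions and solvability of elliptic systems]
{Square function estimates and $L_p$ solvability of non-smooth elliptic systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study complex elliptic systems in divergence form on the half space. The coefficients $A$ are at finite distance, in Dahlberg's Carleson norm, from coefficients $A_0$ that do not depend on the transversal variable. Assuming only G\aa rding's inequality, we prove that the square function and the non-tangential maximal function of a weak solution are comparable in $L_p$ for every $0<p<\infty$, also with $A_\infty$ weights. The bound of the square function answers a question of Auscher and Axelsson. For complex equations it was open even when $A=A_0$ and $p=2$. We also obtain Carleson measure estimates for bounded solutions and a Fatou theorem.

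As an application we extend Dahlberg's perturbation theorem to systems, for every $1<p<\infty$: if the $L_p$ Dirichlet problem is solvable for $A_0$ and $\|A-A_0\|_C$ is small, then it is well-posed for $A$. The main tool is a homogenization of the coefficients on Whitney boxes, with errors that satisfy a Carleson condition by the Kato square root estimate.
\end{abstract}

\maketitle

\section{Introduction}

This article concerns the two classical measures of the size of a solution to an elliptic system, the non-tangential maximal function $\tN(u)$ and the square function $S(u)$, and their use in the Dirichlet problem. We work in $\R^{1+n}_+=\{(t,x): t>0,\ x\in\R^n\}$, $n\ge1$, with weak solutions $u\in W^{1,\mathrm{loc}}_2(\R^{1+n}_+;\C^m)$ of
\begin{equation}\label{eq:divform}
  \divv A\nabla u=0 .
\end{equation}
The coefficients are complex and measurable. We call them \emph{elliptic} if, for some $\Lambda,\kappa>0$,
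\begin{equation}\label{eq:garding}
  \|A\|_\infty\le\Lambda,\qquad
  \re\iint(A\nabla\phi,\nabla\phi)\ge\kappa\iint|\nabla\phi|^2
  \quad\text{for all }\phi\in C_0^\infty(\R^{1+n}_+;\C^m).
\end{equation}
We assume that $\|A-A_0\|_C<\infty$ for some $t$-independent elliptic coefficients $A_0$, where $\|\cdot\|_C$ is the Carleson norm of Dahlberg~\cite{D}.

Our starting point is the theorem of Auscher and Axelsson~\cite[Theorem 2.4]{AA}. Under an accretivity condition stronger than \eqref{eq:garding}, they prove the \emph{a priori} estimate $\|\tN(u-c)\|_2\lesssim\|S(u)\|_2$ for a suitable constant $c$. They also prove that well-posedness of the $L_2$ Dirichlet problem, in the class $S(u)\in L_2$, passes from $A_0$ to $A$ when $\|A-A_0\|_C$ is small. In \cite[Section 11 (iii)]{AA} they ask whether the reverse estimate $\|S(u)\|_2\lesssim\|\tN(u)\|_2$ holds \emph{a priori}.

For real equations the comparison of $S$ and $\tN$ is well understood. It goes back to Fefferman and Stein~\cite{FS} for harmonic functions, and Dahlberg, Jerison and Kenig~\cite{DJK} derived it from the $A_\infty$ property of elliptic measure. For real non-symmetric $t$-independent coefficients it is due to Kenig, Koch, Pipher and Toro~\cite{KKPT} in the plane and to Hofmann, Kenig, Mayboroda and Pipher~\cite{HKMP} in all dimensions. Carleson perturbations are then covered by Fefferman, Kenig and Pipher~\cite{FKP}. The extension of the bound of $S$ by $\tN$ to complex $t$-independent coefficients is recorded as an open problem in \cite[Section 1]{HKMP}, and again by Auscher and Egert~\cite[Section 2.3]{AE}.

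Much less is known for systems. Dahlberg, Kenig, Pipher and Verchota~\cite{DKPV} treat real symmetric constant coefficients on Lipschitz domains. Dindo\v s, Hwang and Mitrea~\cite{DHM} treat a class of systems with a Carleson condition on $\nabla A$. For $A=A_0$, Auscher and Mourgoglou~\cite{AM} bound $\tN$ by $S$ for $p$ in an interval that depends on the operator. Almost everywhere convergence in the $L_2$ theory is due to Auscher and Ros\'en~\cite{AR}.

For the perturbation problem, Dahlberg~\cite{D} showed that small Carleson perturbations of real equations preserve $L_p$ solvability with the same $p$. For complex equations and $p\ne2$ there are results of Hofmann, Mayboroda and Mourgoglou~\cite{HMM}, under De Giorgi--Nash estimates and invertibility of layer potentials, and of Dindo\v s and Pipher~\cite{DP}, under $p$-ellipticity. For $t$-independent systems, solvability is known to imply uniqueness in an operator-dependent range of $p$; see \cite{AM,AE}.

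We prove both halves of the comparison for all $0<p<\infty$, and the perturbation theorem for all $1<p<\infty$. No regularity of solutions is assumed.

Several ideas are borrowed. The Kato square root estimate \cite{AHLMcT,AHMcT} is the source of cancellation, as it is in \cite{AA,HKMP}. Correctors, flux correctors and the div-curl argument are standard in homogenization \cite{JKO}. David, Gloria, Qi and Mayboroda~\cite{DGQM} used homogenization on Whitney boxes to prove Carleson measure estimates for certain real, locally periodic coefficients. Our integration by parts, and the normalization of the matrix that precedes it, follow Kenig and Pipher~\cite{KP} and \cite{DHM}. The passage from the Dirichlet problem to an inhomogeneous problem follows Mourgoglou, Poggi and Tolsa~\cite{MPT}, who treat real equations, and the use of boundary reverse H\"older inequalities for systems follows Shen~\cite{Sh}.

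\section{Statement of results}\label{sec:statement}

Let $d:=(1+n)m$. We write $f\in\C^d$ as $f=(f_0,f_\ta)=(f_0,f_1,\dots,f_n)$ with $f_i\in\C^m$, and split matrices into corresponding blocks $M_{ij}$. Operators without the subscript $x$ act in all variables, with $\pd_0=\pd_t$. We write $(\cdot,\cdot)$ for the Hermitian product, $\fint$ for averages, $\mM$ for the Hardy--Littlewood maximal operator on $\R^n$, and $p'$ for the exponent dual to $p$. For a cube $Q\subset\R^n$ of side $\ell(Q)$, let $T_Q:=(0,2\ell(Q))\times Q$.

\begin{defn}
With $W(t,x):=(t/2,2t)\times B(x;t)$, let
\begin{gather*}
  \tN(u)(x):=\sup_{t>0}\Big(\fint_{W(t,x)}|u|^2\Big)^{1/2},\qquad
  S(u)(x):=\Big(\iint_{|y-x|<t}|\nabla u|^2\frac{dtdy}{t^{n-1}}\Big)^{1/2},\\
  \|\E\|_C:=\sup_Q\Big(\frac1{|Q|}\iint_{T_Q}\|\E\|_{L_\infty(W(t,x))}^2\frac{dtdx}t\Big)^{1/2}.
\end{gather*}
We say that $u$ has \emph{trace} $u_0$ if $\fint_{W(t,x)}|u-u_0(x)|^2\to0$ as $t\to0$, for a.e.\ $x\in\R^n$.
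\end{defn}

Our main result is the following.

\begin{thm}\label{thm:main}
Let $A$ and $A_0$ be elliptic, with $A_0$ independent of $t$ and $\|A-A_0\|_C<\infty$. Let $u$ be a weak solution of \eqref{eq:divform}, let $0<p<\infty$, and let $\omega$ be an $A_\infty$ weight on $\R^n$.
\begin{itemize}
\item[(i)] {\rm Square function estimate:} $\|S(u)\|_{L_p(\omega)}\lesssim\|\tN(u)\|_{L_p(\omega)}$.
\item[(ii)] {\rm Maximal function estimate:} If $S(u)\in L_p(\omega)$, there is a unique $c\in\C^m$ such that $\|\tN(u-c)\|_{L_p(\omega)}\lesssim\|S(u)\|_{L_p(\omega)}$.
\item[(iii)] {\rm Carleson measure estimate:} For all cubes $Q$,
$$\iint_{T_Q}|\nabla u|^2\,tdtdx\lesssim|Q|\,\|\tN(u)\|_\infty^2.$$
\item[(iv)] {\rm Boundary behaviour:} If $S(u)\in L_p(\omega)$, or $\tN(u)\in L_p(\omega)$, or $\tN(u)\in L_\infty$, then $u$ has a trace.
\end{itemize}
\end{thm}

The implicit constants depend on $n,m,\Lambda,\kappa$, on an upper bound for $\|A-A_0\|_C$, and in (i) and (ii) on $p$ and the $A_\infty$ constants of $\omega$. The hypotheses of \cite[Theorem 2.4]{AA} imply ours, by \cite[Lemma 2.2]{AA}.

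We turn to the Dirichlet problem. Let $V$ be the completion of $C_0^\infty(\R^{1+n}_+;\C^m)$ in the norm $\|\nabla v\|_2$. Hardy's inequality $\|v/t\|_2\le2\|\nabla v\|_2$ holds in $V$. For $\varphi\in C_0^\infty(\R^n;\C^m)$ with an extension $\Phi\in C_0^\infty(\R^{1+n};\C^m)$, the Lax--Milgram lemma gives a unique solution $P_A\varphi\in\Phi+V$ of \eqref{eq:divform}. As usual, we call the $L_p$ Dirichlet problem for $A$ \emph{solvable} if
\begin{equation}\label{eq:solvable}
  \|\tN(P_A\varphi)\|_p\le C_p\|\varphi\|_p\qquad\text{for all }\varphi\in C_0^\infty(\R^n;\C^m).
\end{equation}

\begin{thm}\label{thm:dir}
Let $1<p<\infty$. Let $A_0$ be elliptic and $t$-independent, and assume that its $L_p$ Dirichlet problem is solvable. There is $\eps_0>0$, depending on $n,m,\Lambda,\kappa,p,C_p$, such that the following holds if $\|A-A_0\|_C<\eps_0$.
\begin{itemize}
\item[(i)] {\rm Solvability:} $A$ is elliptic and its $L_p$ Dirichlet problem is solvable.
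\item[(ii)] {\rm Well-posedness:} For each $\varphi\in L_p(\R^n;\C^m)$ there is a unique weak solution $u$ of \eqref{eq:divform} with $\tN(u)\in L_p$ and trace $\varphi$. It satisfies
$$\|\tN(u)\|_p\approx\|S(u)\|_p\approx\|\varphi\|_p.$$
\end{itemize}
\end{thm}

Theorem~\ref{thm:main} is proved in Sections~\ref{sec:hom}--\ref{sec:apriori}, and Theorem~\ref{thm:dir} in Section~\ref{sec:dir}. Section~\ref{sec:misc} compares the notions of well-posedness used here and in \cite{AA}.

\section{Road map to the proofs}

Suppose first that the coefficients are a constant matrix $M$. Multiplying the system by $M_{00}^{-1}$ and reordering the mixed derivatives, we can write it as $\divv M^\flat\nabla u=0$, where $(M^\flat f)_0=f_0$. For decaying solutions, integration by parts gives
$$
  \re\iint(M^\flat\nabla u,\nabla u)\,tdtdx=\tfrac12\|u_0\|_2^2 .
$$
The matrix $M^\flat$ need not be elliptic, and this is the obstacle for complex coefficients. The left hand side is nevertheless coercive \emph{on solutions}. Lemma~\ref{lem:frozen} states this in a form that can be localized by a partition of unity, so it survives when $M$ varies slowly.

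Rough $t$-independent coefficients do not vary slowly, but their homogenized coefficients do. In Section~\ref{sec:hom} we attach a constant matrix $M_Q$ to each Whitney box, such that $A\nabla u-M_Q\nabla u$ is small in a weak sense. The errors, and the differences between neighbouring matrices, satisfy a Carleson condition. In Section~\ref{sec:smooth} we use this to replace $u$ by a smooth function $U$ that almost solves a system with slowly varying coefficients. Section~\ref{sec:apriori} proves local estimates for $U$ and concludes by good-$\lambda$ inequalities.

Given Theorem~\ref{thm:main}, the perturbation theorem reduces to an estimate of $\tN(\nabla v)$ for Green potentials $v$ of $A_0^*$. Solvability controls the conormal derivative of $v$. For real equations one passes from there to the interior by positivity. We use analyticity in $t$ instead, which makes the Cauchy problem stable enough.

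\section{Dyadic function spaces}\label{sec:dyadic}

From now on $Q$ and $R$ denote dyadic cubes unless otherwise stated, and $W_Q:=[\ell(Q),2\ell(Q))\times Q$. Two cubes are \emph{neighbours} if the closures of their boxes meet. The \emph{distance} between two cubes is the graph distance for this relation. For $1\le j\le5$, let $W_Q^j$ be the open $j\ell(Q)/20$-neighbourhood of $W_Q$ in the maximum norm. It lies in $\R\times2Q$ and is covered by the boxes of the neighbours of $Q$. Fix a partition of unity $0\le\theta_Q\in C_0^\infty(W_Q^1)$ with $|\nabla^j\theta_Q|\lesssim_j\ell(Q)^{-j}$.

For a sequence $a=(a_Q)\ge0$, let $a_Q^{(k)}$ be the maximum of $a_R$ over the cubes within distance $k$ of $Q$, and set
$$
  \sN a:=\sup_Qa_Q1_Q,\qquad \sS a:=\Big(\sum_Qa_Q^21_Q\Big)^{1/2},\qquad
  \|a\|_\mC^2:=\sup_Q\frac1{|Q|}\sum_{R\subset Q}a_R^2|R|.
$$
We call $a$ a \emph{Carleson sequence} if $\|a\|_\mC<\infty$. In that case $a$ is bounded and $\|a^{(k)}\|_\mC\lesssim_k\|a\|_\mC$. With $\E:=A-A_0$ we use the sequences
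$$
  [f]_Q:=\Big(\fint_{W_Q}|f|^2\Big)^{1/2},\quad g_Q:=\ell(Q)[\nabla u]_Q,\quad e_Q:=\|\E\|_{L_\infty(W_Q)},
$$
and the averages $c_Q:=\fint_{W_Q}u$. Then $\|e\|_\mC\lesssim\|\E\|_C$. The usual change of aperture gives, for all $k\ge0$, $0<p<\infty$ and $\omega\in A_\infty$,
\begin{equation}\label{eq:aperture}
  \|\sN[u]^{(k)}\|_{L_p(\omega)}\approx\|\tN(u)\|_{L_p(\omega)},\qquad
  \|\sS g^{(k)}\|_{L_p(\omega)}\approx\|S(u)\|_{L_p(\omega)}.
\end{equation}
Indeed, $1_Q\lesssim(\mM1_E)^{1/r}$ whenever $E\subset CQ$ and $|E|\approx|Q|$, and one applies the weighted vector-valued maximal inequality \cite{AJ} with $r$ small.

Let $\mA h:=\sum_Q\ell(Q)[h]_Q1_Q$, so that $\iint|h||w|\le\int\mA h\cdot\sN[w]$. For $1<p<\infty$ we need the dyadic forms of the Carleson duality \cite{HR} and of the tent space inequality \cite[Theorem 1(a)]{CMS}:
\begin{gather}
  \|\sN[w]\|_p\lesssim\sup\Big\{\Big|\iint(h,w)\Big|:\ \|\mA h\|_{p'}\le1\Big\},\label{eq:duality}\\
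  \sum_Qe_Qa_Qb_Q|Q|\lesssim\|e\|_\mC\|\sS a\|_p\|\sN b\|_{p'}.\label{eq:cms}
\end{gather}
Here and below, $h$ is an $L_2$ function with compact support in $\R^{1+n}_+$.

We use the following consequences of \eqref{eq:garding} freely; see \cite{B,G}. Caccioppoli's inequality holds, so $g_Q\lesssim[u]_Q^{(1)}$. For some $\delta>0$ and all $a>0$, the $L_{2+\delta}$ average of $\nabla u$ on a box is bounded by its $L_a$ average on a larger box (Meyers' inequality), and the same is true of $u$. These estimates hold up to any part of the boundary on which $u$ vanishes.

A \emph{tree} with top $Q_0$ is a finite family $\mT\ni Q_0$ of subcubes of $Q_0$ which contains, with each $Q$, all cubes between $Q$ and $Q_0$. Let $\mT^k$ be the set of cubes within distance $k$ of $\mT$, and let $\pd^k\mT$ consist of those that are also within distance $k$ of a cube outside $\mT$.

\begin{lem}\label{lem:tree}
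We have $\sum_{Q\in\pd^k\mT}|Q|\lesssim_k|Q_0|$. Consequently $\sum_{Q\in\mT^k}b_Q^2|Q|\lesssim_k\|b\|_\mC^2|Q_0|$ for every sequence $b$.
\end{lem}

\begin{proof}
It suffices to sum over the cubes $Q\in\mT$ that have a neighbour $R\notin\mT$. If $R\not\subset Q_0$, let $P:=Q_0$. Otherwise let $P$ be the maximal subcube of $Q_0$ that contains $R$ and is not in $\mT$. In both cases $\overline Q$ meets $\pd P$ and $\ell(Q)\le2\ell(P)$. The measures of all such cubes $Q$ add up to at most $C|P|$, and the maximal cubes $P$ are disjoint.
\end{proof}

\section{Homogenization of the coefficients}\label{sec:hom}

In Sections~\ref{sec:hom}--\ref{sec:apriori}, $A$, $A_0$ and $u$ are as in Theorem~\ref{thm:main}. Let $\mK$ be the compact set of constant matrices $M$ with $|M|\le\Lambda'$ that satisfy the Legendre--Hadamard condition
\begin{equation}\label{eq:LH}
  \re(M(\zeta\otimes a),\zeta\otimes a)\ge\tfrac\kappa2|\zeta|^2|a|^2,\qquad\zeta\in\R^{1+n},\ a\in\C^m.
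\end{equation}
The constant $\Lambda'\ge\kappa$ depends on $n,m,\Lambda,\kappa$ and is fixed in the proof below.

\begin{prop}\label{prop:hom}
There are matrices $M_Q\in\mK$ and a Carleson sequence $0\le\alpha_Q\le1$, independent of $u$, with the following properties.
\begin{itemize}
\item[(i)] $|M_Q-M_R|\lesssim\alpha_Q+\alpha_R$ if $Q$ and $R$ are neighbours.
\item[(ii)] After rescaling to $\ell(Q)=1$, we have for all $\phi\in C_0^\infty(W_Q^5;\C^d)$
$$\Big|\iint((A-M_Q)\nabla u,\phi)\Big|\lesssim\alpha_Q\,g_Q^{(1)}\,\|\phi\|_{C^2}.$$
\end{itemize}
\end{prop}

The proof rests on the following known form of the Kato estimate.

\begin{lem}\label{lem:kato}
Let $\mL=-\divv_x\mathbf a\nabla_x$ be a system on $\R^n$, of any size, with bounded coefficients and $\re\int(\mathbf a\nabla_xf,\nabla_xf)\gtrsim\|\nabla_xf\|_2^2$. Let $\|F\|_\infty\le1$. For $s>0$ there are solutions $w_s$ of $s^{-2}w_s+\mL w_s=\divv_xF$ such that, for all $x$ and all cubes $Q$,
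$$
  \fint_{B(x;s)}|w_s/s|^2+|\nabla_xw_s|^2\lesssim1,\qquad
  \int_0^{\ell(Q)}\!\!\int_Q|w_s/s|^2\frac{dxds}s\lesssim|Q|.
$$
\end{lem}

\begin{proof}[Proof of Proposition~\ref{prop:hom} modulo Lemma~\ref{lem:kato}]
(i) \emph{Correctors.} Since $A_0$ is $t$-independent, it satisfies G\aa rding's inequality on all of $\R^{1+n}$. Testing with $\psi(\eps t)\chi(x)$ and letting $\eps\to0$ gives $\re\int_{\R^n}(A_0^*\nabla\chi,\nabla\chi)\ge\kappa\|\nabla\chi\|_2^2$ for functions of $x$ alone, where $\nabla\chi=(0,\nabla_x\chi)$.

For a standard basis vector $\xi\in\C^d$ and $s>0$, we seek $\chi:\R^n\to\C^m$ and $\sigma_1,\dots,\sigma_n:\R^n\to\C^d$ such that
\begin{equation}\label{eq:corrector}
  q:=A_0^*(\xi+\nabla\chi),\qquad s^{-2}\chi=\sum_{j=1}^n\pd_jq_j,\qquad s^{-2}\sigma_j-\Delta_x\sigma_j=\pd_jq .
\end{equation}
For the unknown $(\chi,\sigma')$ with $\sigma':=\delta\sigma$, this is a single system as in Lemma~\ref{lem:kato}. Its quadratic form is
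$$
  \int(A_0^*\nabla\chi,\nabla\chi)+|\nabla_x\sigma'|^2+\delta\sum_{j=1}^n(A_0^*\nabla\chi,\pd_j\sigma'_j),
$$
which is coercive for a small $\delta=\delta(n,\Lambda,\kappa)$. We take the solutions given by the lemma, and write $\chi^\xi,q^\xi,\dots$ when $\xi$ matters. The numbers $\gamma_Q$ given by
$$
  \gamma_Q^2:=\sum_\xi\int_{\ell(Q)}^{2\ell(Q)}\fint_{9Q}\big(|\chi^\xi/s|^2+|\sigma^\xi/s|^2\big)\frac{dxds}s
$$
form a Carleson sequence.

Fix $Q$, rescaled so that $\ell(Q)=1$. Choose $s\in[1,2]$ for which
$$
  \|\chi\|_{L_2(9Q)}+\|\sigma\|_{L_2(9Q)}\lesssim\gamma_Q,\qquad
  \|\nabla\chi\|_{L_2(9Q)}+\|\nabla_x\sigma\|_{L_2(9Q)}\lesssim1
$$
for all $\xi$. The tempered distribution $\pd_k\sigma_j-\pd_j\sigma_k$ is annihilated by $s^{-2}-\Delta_x$, so it vanishes. Hence $\tilde q:=q+\sum_j\pd_j\sigma_j$ satisfies $\pd_k\tilde q=s^{-2}\sigma_k$. Define $M$ by $M^*\xi:=\fint_{9Q}\tilde q^{\,\xi}$. Then $|M|\le\Lambda'$, which fixes $\Lambda'$. Write $q-M^*\xi=(\tilde q-M^*\xi)-\sum_j\pd_j\sigma_j$ and apply Poincar\'e's inequality to the first term. We obtain
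\begin{equation}\label{eq:flux}
  \Big|\int(q-M^*\xi,f)\,dx\Big|\lesssim\gamma_Q\|f\|_{W^1_2}\qquad\text{if }\supp f\subset9Q.
\end{equation}

(ii) \emph{A div-curl estimate.} Let $w\in W_2^1(W_Q^5;\C^m)$ and let $\phi\in C_0^\infty(W_Q^5)$ be scalar. We claim that
\begin{equation}\label{eq:divcurl}
  \Big|\iint(\nabla w,(q-M^*\xi)\phi)\Big|\lesssim\gamma_Q\|\nabla w\|_{L_2(W_Q^5)}\|\phi\|_{C^2}.
\end{equation}
We may assume that $w$ has mean zero. Write $\bar\phi\nabla w=\nabla(\bar\phi w)-\nabla\bar\phi\otimes w$. Since $q$ is $t$-independent, \eqref{eq:corrector} shows that the first term contributes $-s^{-2}\iint(\bar\phi w,\chi)$. For the second term we use \eqref{eq:flux} at each $t$. Poincar\'e's inequality now gives \eqref{eq:divcurl}.

Testing \eqref{eq:divform} with $\chi\phi$, we find
\begin{multline*}
  \iint(A\nabla u,\xi\phi)=\iint(A\nabla u,(\xi+\nabla\chi)\phi)+\iint(A\nabla u,\nabla\phi\otimes\chi)\\
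  =\iint(\nabla u,q\phi)+\iint(\E\nabla u,(\xi+\nabla\chi)\phi)+\iint(A\nabla u,\nabla\phi\otimes\chi).
\end{multline*}
By \eqref{eq:divcurl}, property (ii) holds with $M$ and $\gamma_Q+e_Q^{(1)}$ in place of $M_Q$ and $\alpha_Q$.

(iii) \emph{Neighbours.} Let $R$ be a neighbour of $Q$ with $\ell(R)\ge1$, and denote the objects attached to $R$ by primes. Then $2Q\subset9R$ and
$$
  \divv A_0^*\nabla(\chi-\chi')=s^{-2}\chi-(s')^{-2}\chi'.
$$
Caccioppoli's inequality on $\R^n$ gives $\|q-q'\|_{L_2(Q)}\lesssim\gamma_Q+\gamma_R$. Now apply \eqref{eq:flux} for both cubes, with $f$ a fixed bump function in $Q$ times a unit vector. This gives $|M-M'|\lesssim\gamma_Q+\gamma_R$.

(iv) \emph{Ellipticity.} Let $\Phi\in C_0^\infty(W_Q^5;\C^m)$. Write $\nabla\Phi=\sum_\xi\Phi_\xi\xi$ and put $\tilde\Phi:=\Phi+\sum_\xi\Phi_\xi\chi^\xi$. Allowing constants to depend on $\|\Phi\|_{C^3}$, we have $\|\nabla\tilde\Phi\|_2\lesssim1$, $\|\tilde\Phi-\Phi\|_2\lesssim\gamma_Q$, and $A_0^*\nabla\tilde\Phi=\sum_\xi\Phi_\xi q^\xi+O(\gamma_Q)$ in $L_2$. By \eqref{eq:divcurl} and an integration by parts,
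$$
  \iint(A_0^*\nabla\tilde\Phi,\nabla\tilde\Phi)=\iint(M^*\nabla\Phi,\nabla\tilde\Phi)+O(\gamma_Q)
  =\iint(M^*\nabla\Phi,\nabla\Phi)+O(\gamma_Q).
$$
Likewise $\|\nabla\tilde\Phi\|_2^2\ge\|\nabla\Phi\|_2^2+2\re\iint(\nabla\Phi,\nabla(\tilde\Phi-\Phi))\ge\|\nabla\Phi\|_2^2-O(\gamma_Q)$. Therefore
$$
  \re\iint(M\nabla\Phi,\nabla\Phi)\ge\kappa\|\nabla\Phi\|_2^2-O(\gamma_Q).
$$
Take $\Phi(X)=\psi(X)e^{iK\zeta\cdot X}a$, where $|\zeta|=|a|=1$ and $\psi$ is a fixed bump function with $\|\psi\|_2=1$. Then
$$
  \re(M(\zeta\otimes a),\zeta\otimes a)\ge\kappa-C/K-C_K\gamma_Q.
$$
Choosing $K$ large, we get $\eps_1\in(0,1)$ such that $M\in\mK$ whenever $\gamma_Q\le\eps_1$.

If $\gamma_Q+e_Q^{(1)}\le\eps_1$, set $M_Q:=M$ and $\alpha_Q:=\gamma_Q+e_Q^{(1)}$. Otherwise set $M_Q:=\kappa I$ and $\alpha_Q:=1$, in which case both properties are trivial. Since $\alpha\le(\gamma+e^{(1)})/\eps_1$, it is a Carleson sequence.
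\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:kato}]
For $F\in L_2$, let $w_s:=s^2(1+s^2\mL)^{-1}\divv_xF$. Testing the equation with exponential weights gives the Gaffney estimate
$$
  \|w_s/s\|_{L_2(E)}+\|\nabla_xw_s\|_{L_2(E)}\lesssim e^{-c\dist(E,\supp F)/s}\|F\|_2.
$$
The Kato theorem for systems \cite{AHMcT}, see also \cite{AKMc}, states that $\|\mL^{1/2}f\|_2\approx\|\nabla_xf\|_2$. With the quadratic estimates for maximal accretive operators it yields
$$
  \int_0^\infty\|s(1+s^2\mL)^{-1}\mL f\|_2^2\frac{ds}s\lesssim\|\nabla_xf\|_2^2,
$$
and by density this holds whenever $\nabla_xf\in L_2$. By the Lax--Milgram lemma, $\divv_xF=\mL f$ with $\|\nabla_xf\|_2\lesssim\|F\|_2$. So $\int_0^\infty\|w_s/s\|_2^2\,ds/s\lesssim\|F\|_2^2$.

For bounded $F$, define $w_s$ by summing over annuli. The Gaffney estimate gives convergence and the first bound. For the second, use the square function estimate for $F1_{3Q}$ and the Gaffney estimate for the rest of $F$.
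\end{proof}

\section{Reduction to a smooth equation}\label{sec:smooth}

For $M\in\mK$ the block $M_{00}$ is invertible. Define $M^\flat$ by
$$
  (M^\flat f)_0:=f_0,\qquad
  (M^\flat f)_j:=M_{00}^{-1}\Big((M_{0j}+M_{j0})f_0+\sum_{k=1}^nM_{jk}f_k\Big),\quad1\le j\le n.
$$
The map $M\mapsto M^\flat$ is Lipschitz on $\mK$, and $\divv M^\flat\nabla=M_{00}^{-1}\divv M\nabla$. We set
$$
  H:=\sum_Q\theta_QM_Q^\flat,\qquad\beta_Q:=\alpha_Q^{(1)},\qquad G_Q:=g_Q^{(2)}.
$$
Then $(Hf)_0=f_0$. By Proposition~\ref{prop:hom}(i),
\begin{equation}\label{eq:H}
  |H-M_Q^\flat|+t|\nabla H|+t^2|\nabla^2H|\lesssim\beta_Q\qquad\text{on }W_Q.
\end{equation}

\subsection{A smooth substitute for the solution}

\begin{prop}\label{prop:U}
There is $U\in C^\infty(\R^{1+n}_+;\C^m)$ such that, on each $W_Q$ and for each $\eps>0$,
\begin{gather}
  t|\nabla U|+t^2|\nabla^2U|+t^3|\nabla^3U|\lesssim G_Q,\label{eq:U1}\\
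  t^2|\divv H\nabla U|\lesssim\beta_QG_Q,\label{eq:U2}\\
  [u-U]_Q\le(\eps+C_\eps\beta_Q)G_Q.\label{eq:U3}
\end{gather}
\end{prop}

\begin{proof}
For $M\in\mK$, the system $\divv M\nabla$ has a fundamental solution $\Gamma_M$ that is locally integrable and smooth away from $0$, with $\nabla\Gamma_M$ homogeneous of degree $-n$. All bounds are uniform in $M$.

Rescale to $\ell(Q)=1$ and take $\eta\in C_0^\infty(W_Q^5)$ equal to $1$ on $W_Q^4$. Put
$$
  z_Q:=-\Gamma_{M_Q}*\divv\big(\eta(A-M_Q)\nabla u\big),\qquad U_Q:=u-z_Q.
$$
Then $\divv M_Q\nabla U_Q=0$ in $W_Q^4$. By the theorems of Young and Plancherel, $\|z_Q\|_{W^1_2(W_Q^5)}\lesssim g_Q^{(1)}$. Interior regularity then gives $\|\nabla U_Q\|_{C^4(W_Q^3)}\lesssim g_Q^{(1)}$. Moving the convolution onto a test function and applying Proposition~\ref{prop:hom}(ii), we get
\begin{equation}\label{eq:zweak}
  \Big|\iint(z_Q,\phi)\Big|\lesssim\alpha_Qg_Q^{(1)}\|\phi\|_{C^2},\qquad\phi\in C_0^\infty(W_Q^5;\C^m).
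\end{equation}
Compare $z_Q$ with its mollification at a small scale $\eps$. The $W^1_2$ bound and \eqref{eq:zweak} give $[z_Q]_Q\lesssim(\eps+C_\eps\alpha_Q)g_Q^{(1)}$.

Let $R$ be a neighbour of $Q$, and let $D:=U_R-U_Q=z_Q-z_R$ on $O:=W_Q^3\cap W_R^3$. Then
$$
  \divv M_Q\nabla D=\divv(M_Q-M_R)\nabla U_R,
$$
and the right hand side has $C^3(O)$ norm $\lesssim\beta_QG_Q$. Also $|\iint(D,\phi)|\lesssim\beta_QG_Q\|\phi\|_{C^2}$ for $\phi\in C_0^\infty(O;\C^m)$, by \eqref{eq:zweak}. Take $\eta'\in C_0^\infty(O)$ equal to $1$ on $W_Q^2\cap W_R^2$ and represent $\eta'D$ by means of $\Gamma_{M_Q}$. At points of $W_Q^1\cap W_R^1$, the terms containing derivatives of $\eta'$ are integrals of $D$ against smooth test functions. Hence
$$\|D\|_{C^3(W_Q^1\cap W_R^1)}\lesssim\beta_QG_Q.$$

Let $U:=\sum_Q\theta_QU_Q$. On $W_Q$ we have $U-U_Q=\sum_R\theta_R(U_R-U_Q)$, so $\|U-U_Q\|_{C^3(W_Q)}\lesssim\beta_QG_Q$. The three estimates follow from this, the bounds on $U_Q$ and $z_Q$, and \eqref{eq:H}.
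\end{proof}

\subsection{Coercivity for constant coefficients}

\begin{lem}\label{lem:frozen}
There are $c,C>0$ such that, for all $M\in\mK$ and $f\in C_0^\infty(\R^{1+n}_+;\C^d)$,
$$
  c\iint|f|^2\,t\le\re\iint(M^\flat f,f)\,t+C\iint\big(|\divv M^\flat f|^2+|\curl f|^2\big)\,t^3 .
$$
Here $\curl f=(\pd_if_j-\pd_jf_i)_{0\le i,j\le n}$.
\end{lem}

\begin{proof}
Take the Fourier transform in $x$, with dual variable $\zeta$. By scaling in $t$ it suffices to treat $|\zeta|=1$, so $f$ is now a function of $t$ alone. Let $\Pi$ be the orthogonal projection in $(\C^m)^n$ onto the complement of $\zeta\otimes\C^m$. Define a matrix $B$ by
$$
  (Bf)_0:=-i\sum_{j=1}^n\zeta_j(M^\flat f)_j,\qquad(Bf)_\ta:=i\zeta\otimes f_0+\Pi f_\ta.
$$
Since $|\Pi f_\ta|$ is bounded by the tangential curl, the function $r:=f'-Bf$ is bounded by the transforms of $\divv M^\flat f$ and $\curl f$.

(i) Let $F$ be a bounded solution of $F'=BF$ on $(0,\infty)$. Since $(\Pi F_\ta)'=\Pi F_\ta$, we have $\Pi F_\ta=0$. Thus $F=(y',i\zeta\otimes y)$ for a function $y(t)$, and $y(t)e^{i\zeta\cdot x}$ is annihilated by $\divv M\nabla$. By \eqref{eq:LH}, $B$ therefore has no eigenvalue on the imaginary axis. Its spectral projections $E^\pm$ for the right and left half planes depend continuously on $(M,\zeta)$, which ranges over a compact set. So the exponential bounds used below are uniform.

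Suppose that $F(0)$ is in the range of $E^-$. The equation gives $\frac12(|y|^2)''=\re(M^\flat F,F)$, whence
$$
  \re\int_0^\infty(M^\flat F,F)\,tdt=\tfrac12|y(0)|^2 .
$$
If $y(0)=0$, integration by parts gives $\int_0^\infty(MF,F)\,dt=0$. Extending $y$ by zero and using Plancherel's theorem and \eqref{eq:LH}, we find $y=0$. By compactness, $|y(0)|\gtrsim|F(0)|$. Hence
\begin{equation}\label{eq:positive}
  \re\int_0^\infty(M^\flat F,F)\,tdt\gtrsim\int_0^\infty|F|^2\,tdt .
\end{equation}

(ii) Choose $F(t):=e^{(t-1)B}E^-f(1)$. Then
$$
  f(t)-F(t)=\int_1^te^{(t-s)B}E^-r(s)\,ds-\int_t^\infty e^{(t-s)B}E^+r(s)\,ds,
$$
so $|f-F|(t)\lesssim\int_{\min(t,1)}^\infty e^{-c|t-s|}|r(s)|\,ds$. Hardy's inequality for $t<1$ and Young's inequality for $t>1$ give
$$\int_0^\infty|f-F|^2\,tdt\lesssim\int_0^\infty|r|^2\,t^3dt.$$
Insert $f=F+(f-F)$ in the quadratic form, and use \eqref{eq:positive} and the Cauchy--Schwarz inequality to conclude.
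\end{proof}

\section{The \emph{a priori} estimates}\label{sec:apriori}

Theorem~\ref{thm:main} follows from two local estimates.

\begin{prop}\label{prop:local}
Let $Q_0$ be a dyadic cube, $F\subset Q_0$ a measurable set and $\lambda>0$.
\begin{itemize}
\item[(i)] If $\sN[u]^{(4)}\le\lambda$ on $F$, then $\int_F\sum_{Q\subset Q_0}g_Q^21_Q\lesssim\lambda^2|Q_0|$.
\item[(ii)] If $\sum_{Q\subset Q_0}(g_Q^{(3)})^21_Q\le\lambda^2$ on $F$, then for all $K>0$
$$\Big|\Big\{x\in F:\sup_{x\in Q\subset Q_0}|c_Q-c_{Q_0}|>K\lambda\Big\}\Big|\lesssim|Q_0|/K.$$
\end{itemize}
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:main} modulo Proposition~\ref{prop:local}]
Part (iii) is Proposition~\ref{prop:local}(i) with $F=Q_0$. In the proofs of (i) and (ii) we fix an integer $j>0$ and use only cubes with $2^{-j}\le\ell(Q)\le2^j$.

\emph{Part} (i). Let $S_j$ be the corresponding truncation of $\sS g$, and let $N:=\sN[u]^{(4)}$. By Caccioppoli's inequality, $S_j\le C_jN$. The set $\{S_j>\lambda\}$ is the disjoint union of the maximal cubes $Q_0$ with $\sum_{Q\supset Q_0}g_Q^2>\lambda^2$. At a point of such a cube where $S_j>2\lambda$, we have $\sum_{Q\subset Q_0}g_Q^21_Q>3\lambda^2$. So Proposition~\ref{prop:local}(i) gives
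$$
  |\{x\in Q_0:S_j>2\lambda,\ N\le\gamma\lambda\}|\lesssim\gamma^2|Q_0| .
$$
By the $A_\infty$ property, $\omega\{S_j>2\lambda,\ N\le\gamma\lambda\}\lesssim\gamma^\delta\omega\{S_j>\lambda\}$ for some $\delta>0$. Integrate against $\lambda^{p-1}d\lambda$ and choose $\gamma$ small. If $N\in L_p(\omega)$ we may absorb, and get $\|S_j\|_{L_p(\omega)}\lesssim\|N\|_{L_p(\omega)}$. Now let $j\to\infty$ and use \eqref{eq:aperture}.

\emph{Part} (ii). Let $\Sigma:=\sS g^{(3)}$, and let $Q^j$ be the ancestor of $Q$ of side $2^j$. Poincar\'e's inequality gives $|c_Q-c_R|\lesssim g_Q^{(1)}$ for neighbours. Hence $N_j:=\sup_Q|c_Q-c_{Q^j}|1_Q$ satisfies $N_j\le C_j\Sigma$. The set $\{N_j>\lambda\}$ is the disjoint union of the maximal cubes $Q_0$ with $|c_{Q_0}-c_{Q_0^j}|>\lambda$. If $Q_0$ meets $\{\Sigma\le\gamma\lambda\}$ and $\gamma$ is small, comparison with the parent of $Q_0$ gives $|c_{Q_0}-c_{Q_0^j}|\le3\lambda/2$. So Proposition~\ref{prop:local}(ii) gives
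$$
  |\{x\in Q_0:N_j>2\lambda,\ \Sigma\le\gamma\lambda\}|\lesssim\gamma|Q_0| .
$$
As before, $\|N_j\|_{L_p(\omega)}\lesssim\|\Sigma\|_{L_p(\omega)}$.

Next, $g_Q^{(1)}\le\omega(Q)^{-1/p}\|\Sigma\|_{L_p(\omega)}$, and $\omega(Q^j)$ grows geometrically in $j$. So $c_{Q^j}$ converges to some $c\in\C^m$. The limit does not depend on $Q$, because $Q^j$ and $R^j$ are neighbours for large $j$. Fatou's lemma and the estimate $[u-c]_Q\lesssim|c_Q-c|+g_Q$ prove (ii). The constant $c$ is unique since $\omega(\R^n)=\infty$.

\emph{Part} (iv). By (i), (iii) and \eqref{eq:aperture}, in all three cases $\sum_{\ell(Q)\le1}(g_Q^{(k)})^21_Q<\infty$ a.e., for every $k$. Let $F$ be a bounded set on which this series converges uniformly for $k=3$. Choose positive $\lambda_j\to0$ such that the sum over $\ell(Q)\le2^{-j}$ is at most $\lambda_j^2$ on $F$. Apply Proposition~\ref{prop:local}(ii), with $K=\lambda_j^{-1/2}$, to the cubes of side $2^{-j}$ that meet $F$. Outside a subset of $F$ of measure $\lesssim_F\lambda_j^{1/2}$, the averages $c_Q$ with $x\in Q$ and $\ell(Q)\le2^{-j}$ differ by at most $2\lambda_j^{1/2}$. Hence $c_Q$ has a limit $u_0(x)$ as $Q$ shrinks to $x$, for a.e.\ $x\in F$. By Egorov's theorem this holds for a.e.\ $x\in\R^n$. Since also $g_Q^{(k)}\to0$, Poincar\'e's inequality gives $[u-u_0(x)]_Q^{(k)}\to0$ for every $k$. So $u_0$ is the trace of $u$.
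\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:local}]
Assume $F\ne\emptyset$. Let $\mT$ be the tree of cubes $Q\subset Q_0$ that meet $F$ and have $\ell(Q)\ge2^{-j}\ell(Q_0)$. We prove estimates that are uniform in $j$, and then let $j\to\infty$.

Put $\Psi:=\sum_{Q\in\mT}\theta_Q$, which is supported in the boxes of $\mT^1$. Let $\delta_Q:=1$ if $Q\in\pd^2\mT$ and $\delta_Q:=0$ otherwise. Then $t|\nabla\Psi|+t^2|\nabla^2\Psi|\lesssim\delta_Q$ on $W_Q$. If $Q\in\mT$ and $\delta_Q=0$, then $\Psi=1$ on $W_Q^1$. By Lemma~\ref{lem:tree}, the numbers $b_{k,Q}:=\beta_Q^{(k)}+\delta_Q$ satisfy
\begin{equation}\label{eq:pack}
  \sum_{Q\in\mT^1}b_{k,Q}^2|Q|\lesssim_k|Q_0| .
\end{equation}

\emph{Proof of} (i). By Caccioppoli's inequality, $g_Q\lesssim\lambda$ on $\mT^3$. So $G_Q\lesssim\lambda$ for $Q\in\mT^1$, and $|U|\lesssim\lambda$ on these boxes by \eqref{eq:U1} and \eqref{eq:U3}. Set
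$$
  J:=\lambda^2|Q_0|+\sum_{Q\in\mT}g_Q^2|Q|<\infty,\qquad E:=(\lambda^2|Q_0|J)^{1/2}.
$$
We must show that $J\lesssim\lambda^2|Q_0|$. Lemma~\ref{lem:tree} gives $\sum_{\mT^1}G_Q^2|Q|\lesssim J$. With \eqref{eq:pack} we get
\begin{equation}\label{eq:errors}
  \sum_{Q\in\mT^1}\big(b_{k,Q}\lambda G_Q+b_{k,Q}^2\lambda^2\big)|Q|\lesssim_kE .
\end{equation}

Let $f:=\Psi\nabla U$. Integrating by parts and using $(H\nabla U)_0=\pd_tU$, we obtain
\begin{multline*}
  \re\iint(Hf,f)\,t=-\re\iint(\divv H\nabla U,U)\Psi^2t\\
  -\re\iint(H\nabla U,\nabla\Psi^2\otimes U)\,t+\tfrac12\iint|U|^2\pd_t\Psi^2 .
\end{multline*}
By \eqref{eq:U1}, \eqref{eq:U2} and \eqref{eq:errors}, this implies
\begin{equation}\label{eq:upper}
  \re\iint(Hf,f)\,t\lesssim E .
\end{equation}

To bound this form from below, we freeze the coefficients. Take a real $\vartheta\in C_0^\infty(-1,1)$ with $\sum_{l\in\Z}\vartheta(\cdot-l)^2=1$. For $0<\eps<1$ and $\nu\in\Z^{1+n}$, let
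$$
  \eta_\nu(t,x):=\vartheta(\eps\ln t-\nu_0)\prod_{i=1}^n\vartheta\big(\eps e^{-(\nu_0+1)/\eps}x_i-\nu_i\big).
$$
Then $\sum_\nu\eta_\nu^2=1$ and $\sum_\nu t^2|\nabla\eta_\nu|^2\lesssim\eps^2$. The cubes whose boxes meet $\supp\eta_\nu$ are within distance $k=k(\eps)$ of each other. Let $M_\nu$ be the matrix $M_R$ of one of them. By Proposition~\ref{prop:hom}(i) and \eqref{eq:H}, we have $|H-M_\nu^\flat|\lesssim_k\beta_Q^{(k)}$ on $W_Q\cap\supp\eta_\nu$. On this set, \eqref{eq:H}, \eqref{eq:U1} and \eqref{eq:U2} therefore give
$$
  t^2|\divv M_\nu^\flat f|+t^2|\curl f|\lesssim_kb_{k,Q}G_Q .
$$
Apply Lemma~\ref{lem:frozen} to $M_\nu$ and $\eta_\nu f$, and sum over $\nu$. Using $G_Q\lesssim\lambda$ and \eqref{eq:errors}, we get
$$
  c\iint|f|^2\,t\le\re\iint(Hf,f)\,t+C\eps^2\iint|f|^2\,t+C_\eps E,
$$
where $c$ and $C$ do not depend on $\eps$. Fix $\eps$ small. By \eqref{eq:upper}, $\iint|f|^2\,t\lesssim E$.

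Finally we return to $u$. If $Q\in\mT$ and $\delta_Q=0$, then the inequalities of Caccioppoli and Poincar\'e, with \eqref{eq:U3}, give for any new $\eps>0$
$$
  g_Q\lesssim\inf_{a\in\C^m}\Big(\fint_{W_Q^1}|u-a|^2\Big)^{1/2}
  \lesssim\ell(Q)[f]_Q^{(1)}+\eps g_Q^{(3)}+C_\eps\beta_Q^{(1)}\lambda .
$$
The remaining cubes of $\mT$ contribute at most $C\lambda^2|Q_0|$ to $J$. Summing squares yields $J\le CE+C\eps^2J+C_\eps\lambda^2|Q_0|$. Choosing $\eps$ small proves (i).

\emph{Proof of} (ii). The smallest cube of $\mT$ containing a given point meets $F$. So $\sum_{\mT}(g_Q^{(3)})^21_Q\le\lambda^2$ everywhere, and it follows that
\begin{equation}\label{eq:Gbounds}
  G_Q\le\lambda\quad\text{for }Q\in\mT^1,\qquad\sum_{Q\in\mT^1}G_Q^2|Q|\lesssim\lambda^2|Q_0| .
\end{equation}
Let $w:=U-t\pd_tU$ and $Y:=t\Psi(H\nabla U)_\ta$. We have
$$\pd_tw=-t\pd_t^2U=t\divv_x(H\nabla U)_\ta-t\divv H\nabla U.$$
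Hence on $\Omega:=\bigcup_{Q\in\mT}W_Q$ we can write
$$
  \pd_tw=\divv_xY+r,\qquad t|r|\lesssim b_{0,Q}G_Q\ \text{ on }W_Q.
$$
By \eqref{eq:pack} and \eqref{eq:Gbounds}, $\iint_\Omega|r|\lesssim\lambda|Q_0|$.

The function $Y$ is smooth, supported in the boxes of $\mT^1$, and satisfies $|Y|+t^2|\nabla_x^2Y|\lesssim G_Q$ on $W_Q$. Put $Z_s:=\int_s^\infty\divv_xY\,dt$. Since $\int_0^\infty t^2|\zeta|^2(1+t^2|\zeta|^2)^{-2}\,dt/t\lesssim1$, Plancherel's theorem and the Cauchy--Schwarz inequality give
$$
  \|Z_0\|_2^2\lesssim\iint\big(|Y|^2+|t^2\Delta_xY|^2\big)\frac{dtdx}t\lesssim\lambda^2|Q_0| .
$$
If $\phi_s$ is a standard mollifier on $\R^n$ at scale $s$, then
$$
  |\phi_s*(Z_0-Z_s)|\lesssim\frac1s\int_0^s\lambda\,dt=\lambda,\qquad
  |Z_s-\phi_s*Z_s|\lesssim s\int_s^\infty\frac\lambda{t^2}\,dt=\lambda.
$$
Thus $\sup_s|Z_s|\lesssim\mM Z_0+\lambda$.

For $x\in Q\in\mT$ we have $|c_Q-w(\ell(Q),x)|\lesssim\lambda$, by \eqref{eq:U1} and \eqref{eq:U3}. The segment from $(\ell(Q),x)$ to $(\ell(Q_0),x)$ lies in $\Omega$. Integrating $\pd_tw$ along it, we find
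$$
  |c_Q-c_{Q_0}|\lesssim\lambda+\mM Z_0(x)+\int_0^\infty(1_\Omega|r|)(t,x)\,dt .
$$
The right hand side has $L_1(Q_0)$ norm $\lesssim\lambda|Q_0|$. Chebyshev's inequality proves (ii).
\end{proof}

\section{The Dirichlet problem}\label{sec:dir}

Throughout this section $A_0$ is elliptic and $t$-independent, and $P:=P_{A_0}$. For $h\in L_2$ with compact support in $\R^{1+n}_+$, let $v=v_h\in V$ solve $-\divv A_0^*\nabla v=h$. By Hardy's inequality, $\|\nabla v\|_2\lesssim\|th\|_2$. The conormal derivative of $v$ is the distribution $k=k_h$ on $\R^n$ given by
$$
  \langle k,\varphi\rangle:=\iint(h,\Phi)-\iint(A_0^*\nabla v,\nabla\Phi),
$$
where $\Phi$ is a $C_0^\infty$ extension of $\varphi$. We may change $\Phi$ by an element of $V$. Taking $\Phi=P\varphi$ gives $\langle k,\varphi\rangle=\iint(h,P\varphi)$. So if the $L_p$ Dirichlet problem for $A_0$ is solvable, then
\begin{equation}\label{eq:conormal}
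  \|k_h\|_{p'}\lesssim\|\mA h\|_{p'} .
\end{equation}
The main step is to improve this to an interior estimate.

\begin{prop}\label{prop:green}
If $1<p<\infty$ and the $L_p$ Dirichlet problem for $A_0$ is solvable, then $\|\sN[\nabla v_h]\|_{p'}\lesssim\|\mA h\|_{p'}$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:dir} modulo Proposition~\ref{prop:green}]
Since $\|\E\|_\infty\lesssim\|\E\|_C$, the coefficients $A$ are elliptic when $\eps_0$ is small, and the constants of Theorem~\ref{thm:main} are uniform. By \eqref{eq:cms} and Proposition~\ref{prop:green}, every $u\in W_2^{1,\mathrm{loc}}$ satisfies
\begin{equation}\label{eq:pert}
  \iint|\E||\nabla u||\nabla v_h|\lesssim\|\E\|_C\,\|\sS g\|_p\,\|\mA h\|_{p'} .
\end{equation}
Here $g_Q$ may be replaced by $0$ whenever $\E$ vanishes on $W_Q$.

(i) \emph{Solvability.} Let $u:=P_A\varphi$. Then $u-P\varphi\in V$ and
$$\iint(u-P\varphi,h)=-\iint(\E\nabla u,\nabla v_h).$$
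Assume first that $\E$ has compact support in $\R^{1+n}_+$. Then \eqref{eq:pert} and \eqref{eq:duality} show that $\tN(u)\in L_p$. Together with Theorem~\ref{thm:main}(i), they give
$$
  \|\tN(u)\|_p\le C\|\varphi\|_p+C\eps_0\|\tN(u)\|_p,
$$
and we absorb the last term. In general, let $\E_j$ be the restrictions of $\E$ to an exhausting sequence of compact sets, and let $u_j:=P_{A_0+\E_j}\varphi$. Then $\|\nabla(u_j-u)\|_2\lesssim\|(\E-\E_j)\nabla u\|_2\to0$. So $u_j\to u$ in $L_2^{\mathrm{loc}}$, and Fatou's lemma gives \eqref{eq:solvable} for $A$.

(ii) \emph{Existence.} For $w\in V$, Hardy's inequality gives $\sum_{\ell(Q)\le1}[w]_Q^2|Q|<\infty$, so $w$ has trace $0$. Hence $P_A\varphi$ has trace $\varphi$. Every solution with $\tN(u)\in L_p$ has a trace by Theorem~\ref{thm:main}(iv), and $|u_0|\le\tN(u)$. By density we obtain, for each $\varphi\in L_p$, a solution with trace $\varphi$ and $\|\tN(u)\|_p\approx\|\varphi\|_p$. Theorem~\ref{thm:main} gives $\|S(u)\|_p\approx\|\tN(u)\|_p$, since the constant $c$ must vanish.

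(iii) \emph{Uniqueness.} Let $u$ be a solution with $\tN(u)\in L_p$ and trace $0$, and let $v=v_h$. Take $\eta\in C_0^\infty(\R^{1+n}_+)$ with $0\le\eta\le1$ and $\eta=1$ on $\supp h$. Test the equation for $v$ with $\eta u$, and the equation for $u$ with $\eta v$. This gives
\begin{equation}\label{eq:unique}
  \Big|\iint(u,h)\Big|\le\iint|\E||\nabla u||\nabla v|+C\iint|\nabla\eta|\big(|u||\nabla v|+|\nabla u||v|\big).
\end{equation}
Since $v$ vanishes at $t=0$, Poincar\'e's inequality gives $[\nabla v]_Q+[v]_Q/\ell(Q)\lesssim\fint_Q\sN[\nabla v]$. By Caccioppoli's inequality, the last integral in \eqref{eq:unique} is thus bounded by a constant times
$$
  \int_{\R^n}\sum_Q\|t\nabla\eta\|_{L_\infty(W_Q)}[u]_Q^{(1)}1_Q\cdot\mM(\sN[\nabla v])\,dx .
$$
Choose $\eta=\psi_j(t)\psi(x/\rho)$, where $\psi$ is a bump function equal to $1$ near $0$ and $\psi_j$ cuts off at the heights $2^{\pm j}$. As $\rho\to\infty$, the contribution of $\nabla_x\eta$ vanishes. The remaining cubes have $\ell(Q)\approx2^{\pm j}$. Their contribution tends to $0$ as $j\to\infty$ by dominated convergence. Indeed, $\sN[u]^{(1)}\in L_p$ and $\mM(\sN[\nabla v])\in L_{p'}$, while $[u]_Q^{(1)}\to0$ a.e.\ at small scales and $[u]_Q^{(1)}\lesssim|Q|^{-1/p}$ at large scales.

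Now \eqref{eq:pert}, \eqref{eq:duality} and Theorem~\ref{thm:main}(i) give $\|\tN(u)\|_p\le C\eps_0\|\tN(u)\|_p$. Hence $u=0$.
\end{proof}

The proof of Proposition~\ref{prop:green} requires three lemmas. The first is a stability estimate for the Cauchy problem.

\begin{lem}\label{lem:cauchy}
Let $Q$ be a unit cube, $\rho\ge1$ and $\eps>0$, and put $O_a:=(0,a\rho)\times aQ$. Let $v\in W^1_2(O_2)$ solve $\divv A_0^*\nabla v=0$, vanish at $t=0$, and have conormal derivative $k\in L_1(2Q)$ there. Then
$$
  \|\nabla v\|_{L_2(O_1)}\le\eps\|\nabla v\|_{L_2(O_2)}+C\|k\|_{L_1(2Q)},
$$
where $C$ depends only on $\eps,\rho,n,m,\Lambda,\kappa$.
\end{lem}

\begin{proof}
Otherwise there are $t$-independent elliptic coefficients $A_j$ and solutions $v_j$ with
$$\|\nabla v_j\|_{L_2(O_2)}=1,\qquad\|\nabla v_j\|_{L_2(O_1)}>\eps,\qquad\|k_j\|_1\to0.$$
Extend $v_j$ by zero to $t<0$, and let $O:=(-\frac32\rho,\frac32\rho)\times\frac32Q$. The functional $\mu_j(\Phi):=\iint(A_j^*\nabla v_j,\nabla\Phi)$ depends only on $\Phi|_{t=0}$.

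Let $\Phi\in C_0^\infty(O)$ with $\|\nabla\Phi\|_2\le1$, and let $\Phi^s$ be its mollification at a small scale $s$. Take $\psi\in C_0^\infty(-1,1)$ with $\psi(0)=1$. Since $\|\Phi-\Phi^s\|_2\lesssim s$,
$$
  |\mu_j(\Phi)|\le|\mu_j(\Phi^s)|+\big|\mu_j\big(\psi(t/s)(\Phi-\Phi^s)\big)\big|
  \le C_s\|k_j\|_1+C\|\nabla v_j\|_{L_2(O_{7/4}\cap\{t<s\})} .
$$
By the inequalities of H\"older and Meyers, the last term is at most $Cs^\theta$ for some $\theta>0$. So $\mu_j\to0$ in $W_2^{-1}(O)$. By the Lax--Milgram lemma there are solutions $v_j'$ of $\divv A_j^*\nabla v_j'=0$ in $O$ with $v_j-v_j'\to0$ in $W_2^1(O)$.

All $t$-derivatives of $v_j'$ are solutions. Applying Caccioppoli's inequality on $l$ nested sets gives $\|\pd_t^lv_j'\|_{L_2(K)}\le(C_Kl)^l$ for compact $K\subset O$ and $l\ge1$. A subsequence of $v_j$ converges in $L_2(O)$, and the limit inherits these bounds. It is therefore real analytic in $t$, with values in $L_2^{\mathrm{loc}}$. It vanishes for $t<0$, hence in all of $O$. Caccioppoli's inequality at the boundary now gives $\|\nabla v_j\|_{L_2(O_1)}\to0$ along the subsequence, a contradiction.
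\end{proof}

\begin{lem}\label{lem:exterior}
Assume that the $L_p$ Dirichlet problem for $A_0$ is solvable, and let $r:=p'$. If $\ell(Q)=1$ and $h$ vanishes outside $T_Q$, then
$$
  \|\nabla v_h\|_{L_2(\R^{1+n}_+\setminus T_{3Q})}+\|t^{2n+1}\nabla v_h\|_{L_2(T_{3Q})}\lesssim\|\mA h\|_r .
$$
\end{lem}

\begin{proof}
(i) Let $v=v_h$ and $I(\lambda):=\|\nabla v\|_{L_2(\R^{1+n}_+\setminus T_{\lambda Q})}$. We first show that, for every $N$,
\begin{equation}\label{eq:decay}
  I(4^j)\le C_N4^{-jN}I(3)+C_{N,j}\|\mA h\|_r,\qquad j\ge1 .
\end{equation}
Let $\lambda\ge4$ and $\Sigma:=T_{3\lambda Q}\setminus T_{2\lambda Q}$. Test the equation with $\eta^2v$, where $\eta=0$ on $T_{2\lambda Q}$ and $\eta=1$ outside $T_{3\lambda Q}$. Since $v$ vanishes on the base of $\Sigma$, Poincar\'e's inequality gives $I(4\lambda)\lesssim\|\nabla v\|_{L_2(\Sigma)}$.

The part of $\Sigma$ where $x\in7Q$ has relative measure $\lesssim\lambda^{-n}$. By the inequalities of H\"older and Meyers it contributes at most $C\lambda^{-\theta}I(\lambda)$, for some $\theta>0$. The rest of $\Sigma$ is covered by $C\lambda^n$ columns $(0,6\lambda)\times R$, where $\ell(R)=1$ and $2R\cap3Q=\emptyset$. We apply Lemma~\ref{lem:cauchy} to each column and use \eqref{eq:conormal}. For any $\eps>0$ this gives
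$$
  I(4\lambda)\le C\lambda^{-\theta}I(\lambda)+\eps I(3)+C_{\eps,\lambda}\|\mA h\|_r .
$$
Choose $j_0$ with $C4^{-j_0\theta}\le4^{-N}/2$, and put $C_N:=4^{j_0N}$. Then \eqref{eq:decay} is trivial for $j\le j_0$. For larger $j$ it follows by induction, taking $\lambda=4^j$ and $\eps=4^{-(j+1)N}/2$.

(ii) Let $K_l$ be the best constant in $I(3)\le K_l\|\mA h\|_r$, over all $h$ that also vanish for $t<2^{-l}$ and all $A_0$ with the given constants $\Lambda,\kappa,C_p$. This class of coefficients is invariant under translations and dilations. The energy estimate shows that $K_l<\infty$.

For a dyadic $\tau<1$, write $h=h'+\sum_Rh1_{T_R}$, summing over the $\tau^{-n}$ subcubes of $Q$ of side $\tau$. Since $\ell(R)[h]_R\le\ell(R)^{-n}\|\mA h\|_r$ for every $R\subset Q$, we have
\begin{equation}\label{eq:top}
  \|\nabla v_{h'}\|_2\lesssim\|th'\|_2\lesssim\tau^{-2n}\|\mA h\|_r .
\end{equation}
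Rescaling $R$ to unit size introduces the factor $\tau^{(n+1)/2-n/r}\le\tau^{-n}$. Take $\tau=4^{-j}$, so that $T_{4^jR}\subset T_{3Q}$, and apply \eqref{eq:decay} to each $h1_{T_R}$. We obtain
$$
  K_l\le C_N\tau^{N-2n}K_l+C_{N,\tau}.
$$
With $N=2n+1$ and $\tau$ small, this bounds $K_l$ uniformly in $l$. So $I(3)\lesssim\|\mA h\|_r$.

(iii) Apply this last estimate to each $h1_{T_R}$, for any dyadic $\tau<1$, and add \eqref{eq:top}. This gives $\|\nabla v\|_{L_2(\{t>6\tau\})}\lesssim\tau^{-2n}\|\mA h\|_r$. Summing over $\tau$ proves the weighted estimate.
\end{proof}

\begin{lem}\label{lem:open}
If the $L_p$ Dirichlet problem for $A_0$ is solvable, then so is the $L_q$ Dirichlet problem for some $q>p$.
\end{lem}

\begin{proof}
Let $\varphi\in C_0^\infty(\R^n;\C^m)$ and $f:=\sN[P\varphi]\in L_p$. Fix $Q$ and rescale to $\ell(Q)=1$. Write $\varphi=\varphi_1+\varphi_2$ by a smooth cutoff, with $\varphi_1$ supported in $10Q$ and $\varphi_2=0$ on $9Q$. Put $w:=P\varphi_2$.

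Let $h$ vanish outside $T_Q$, let $v=v_h$, and take a cutoff $\eta$ that is $1$ on $T_{3Q}$ and $0$ outside $T_{4Q}$. Testing the equation for $v$ with $\eta w$, and that for $w$ with $\eta v$, we get
$$
  \iint(h,w)=\iint(A_0^*\nabla v,\nabla\eta\otimes w)-\iint(\nabla\eta\otimes v,A_0\nabla w).
$$
By Lemma~\ref{lem:exterior} and Poincar\'e's inequality, this is $\lesssim\|\mA h\|_{p'}\|w\|_{W^1_2(T_{4Q})}$. The boundary estimates for $w$ give
$$
  \|w\|_{W^1_2(T_{4Q})}\lesssim\|w\|_{L_1(T_{8Q})}\lesssim\int_{24Q}\sN[w]\lesssim\int_{24Q}f+\|\varphi_1\|_p .
$$
By \eqref{eq:duality}, the right hand side also bounds $\|\sN[w1_{T_Q}]\|_p$. On $Q$ we have $f\le\sN[w1_{T_Q}]+\sN[P\varphi_1]+\inf_Qf$. Therefore
$$
  \Big(\fint_Qf^p\Big)^{1/p}\lesssim\fint_{24Q}f+\Big(\fint_{24Q}|\varphi|^p\Big)^{1/p}.
$$
By covering, this holds for all cubes, dyadic or not, with $2Q$ in place of $24Q$. Gehring's lemma \cite[Chapter V, Proposition 1.1]{G} gives $q>p$ such that
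$$
  \Big(\fint_Qf^q\Big)^{1/q}\lesssim\Big(\fint_{2Q}f^p\Big)^{1/p}+\Big(\fint_{2Q}|\varphi|^q\Big)^{1/q}.
$$
Multiply by $|Q|^{1/q}$ and let $Q$ increase to $\R^n$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:green}]
By Lemma~\ref{lem:open}, both \eqref{eq:conormal} and Lemma~\ref{lem:exterior} hold with some exponent $r<p'$. Let $v=v_h$, $k=k_h$ and $a_Q:=[\nabla v]_Q$.

Fix $Q$ and rescale to $\ell(Q)=1$. Let $h^1$ be the restriction of $h$ to the union of the boxes $T_R$ for which $\ell(R)=4$ and $R$ meets $4Q$. Split $v=v^1+v^2$ and $k=k^1+k^2$ according to $h=h^1+(h-h^1)$. Then
\begin{equation}\label{eq:near}
  \|k^1\|_r+\|t^{2n+1}\nabla v^1\|_{L_2(T_{4Q})}\lesssim\|\mA h\|_{L_r(12Q)} .
\end{equation}
The function $v^2$ solves the homogeneous equation in $T_{4Q}$ and vanishes at $t=0$. For small $s>0$, Meyers' inequality and then H\"older's inequality give
$$
  \|\nabla v^2\|_{L_2(T_{2Q})}\lesssim\|\nabla v^2\|_{L_s(T_{4Q})}\lesssim\|t^{2n+1}\nabla v^2\|_{L_2(T_{4Q})} .
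$$
So by Lemma~\ref{lem:cauchy} with $\rho=2$, for any $\eps>0$,
$$
  [\nabla v^2]_Q\le\eps\|t^{2n+1}\nabla v^2\|_{L_2(T_{4Q})}+C_\eps\|k^2\|_{L_1(2Q)}.
$$
Insert $v^2=v-v^1$ and $k^2=k-k^1$, use \eqref{eq:near}, and rename $\eps$. In scale invariant form the result is
\begin{equation}\label{eq:linear}
  a\le\eps\mR a+C_\eps b,
\end{equation}
where
$$
  (\mR a)_Q:=\sum_{\substack{R\subset12Q\\ \ell(R)\le4\ell(Q)}}\Big(\frac{\ell(R)}{\ell(Q)}\Big)^{2n+1}a_R,\qquad
  b_Q:=\fint_{12Q}|k|+\Big(\fint_{12Q}(\mA h)^r\Big)^{1/r}.
$$

The positive operator $\mR$ is bounded in the norm $\sup_Q\ell(Q)^{(n+1)/2}a_Q$, and this norm of $a$ is finite because $\nabla v\in L_2$. So for small $\eps$ we may iterate \eqref{eq:linear} and get $a\le C_\eps\sum_{j\ge0}(\eps\mR)^jb$. Moreover $(\mR a)_Q\lesssim\fint_{12Q}\sN a$ for any sequence $a$, so $\mR$ is also bounded in the norm $\|\sN a\|_{p'}$. For small $\eps$ we conclude that
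$$
  \|\sN a\|_{p'}\lesssim\|\sN b\|_{p'}\lesssim\|\mM k\|_{p'}+\big\|\mM((\mA h)^r)^{1/r}\big\|_{p'}\lesssim\|\mA h\|_{p'},
$$
by \eqref{eq:conormal} and since $r<p'$.
\end{proof}

\section{Miscellaneous remarks and open questions}\label{sec:misc}

(i)
The question in \cite[Section 11 (iii)]{AA} has a second part: does $\sup_{t>0}\|u(t,\cdot)\|_2<\infty$ imply $S(u)\in L_2$? The answer is no, already within the family of coefficients of \cite{KKPT}. Take $n=m=1$ and
$$
  A=\begin{bmatrix}1&\sgn x\\-\sgn x&1\end{bmatrix},\qquad u(t,x)=\im\,(|x|+it)^{-1/2}.
$$
The function $u$ is continuous, and harmonic for $x\ne0$. The flux $\pd_xu-\sgn(x)\pd_tu$ vanishes at $x=0\pm$, so $u$ solves \eqref{eq:divform}. Since $|u|\lesssim t(t+|x|)^{-3/2}$, homogeneity shows that $\|u(t,\cdot)\|_2$ is finite and independent of $t$. But $\|\nabla u(t,\cdot)\|_2=c/t$ with $c>0$, so $S(u)\notin L_2$.

(ii)
Well-posedness in \cite[Theorem 2.4(ii)]{AA} means unique solvability in the class $S(u)\in L_2$, and the solutions need not be the variational ones. By Theorem~\ref{thm:main}, this class coincides modulo constants with the class $\tN(u)\in L_2$. So that theorem holds in the non-tangential class as well, uniqueness included. Theorem~\ref{thm:dir} covers all $1<p<\infty$, but starts from the estimate \eqref{eq:solvable} for variational solutions. We do not know whether, for every $p$, this can be replaced by well-posedness alone.

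(iii)
In Sections~\ref{sec:smooth} and \ref{sec:apriori} the coefficients enter only through ellipticity and Proposition~\ref{prop:hom}. Hence Theorem~\ref{thm:main} also holds for every elliptic system for which the oscillations $(\fint_{W_Q^5}|A-M_Q|^2)^{1/2}$, with $M_Q:=\fint_{W_Q^5}A$, form a Carleson sequence. Both properties in the proposition then follow from the Cauchy--Schwarz inequality, and \eqref{eq:LH} is obtained for small oscillation with the same test functions $\Phi$.

(iv)
We have not treated the Neumann and regularity problems. Does \cite[Theorem 2.3(ii)]{AA} extend to all $1<p<\infty$? For the Neumann problem, smallness of $\|A-A_0\|_C$ cannot be dropped, even if $p$ is allowed to change, by a recent example of Mourgoglou~\cite{M}.

\begin{thebibliography}{99}

\bibitem{AJ} K. Andersen and R. John, Weighted inequalities for vector-valued maximal functions and singular integrals. \emph{Studia Math.} 69 (1980/81), 19--31.

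\bibitem{AA} P. Auscher and A. Axelsson, Weighted maximal regularity estimates and solvability of non-smooth elliptic systems I. \emph{Invent. Math.} 184 (2011), 47--115.

\bibitem{AE} P. Auscher and M. Egert, On uniqueness results for Dirichlet problems of elliptic systems without DeGiorgi--Nash--Moser regularity. arXiv:1703.09429.

\bibitem{AHLMcT} P. Auscher, S. Hofmann, M. Lacey, A. McIntosh and Ph. Tchamitchian, The solution of the Kato square root problem for second order elliptic operators on $\R^n$. \emph{Ann. of Math.} 156 (2002), 633--654.

\bibitem{AHMcT} P. Auscher, S. Hofmann, A. McIntosh and Ph. Tchamitchian, The Kato square root problem for higher order elliptic operators and systems on $\R^n$. \emph{J. Evol. Equ.} 1 (2001), 361--385.

\bibitem{AM} P. Auscher and M. Mourgoglou, Representation and uniqueness for boundary value elliptic problems via first order systems. arXiv:1404.2687.

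\bibitem{AR} P. Auscher and A. Ros\'en, Weighted maximal regularity estimates and solvability of nonsmooth elliptic systems, II. \emph{Anal. PDE} 5 (2012), 983--1061.

\bibitem{AKMc} A. Axelsson, S. Keith and A. McIntosh, Quadratic estimates and functional calculi of perturbed Dirac operators. \emph{Invent. Math.} 163 (2006), 455--497.

\bibitem{B} A. Barton, Gradient estimates and the fundamental solution for higher-order elliptic systems with rough coefficients. \emph{Manuscripta Math.} 151 (2016), 375--418.

\bibitem{CMS} R. Coifman, Y. Meyer and E. Stein, Some new function spaces and their applications to harmonic analysis. \emph{J. Funct. Anal.} 62 (1985), 304--335.

\bibitem{D} B. Dahlberg, On the absolute continuity of elliptic measures. \emph{Amer. J. Math.} 108 (1986), 1119--1138.

\bibitem{DJK} B. Dahlberg, D. Jerison and C. Kenig, Area integral estimates for elliptic differential operators with nonsmooth coefficients. \emph{Ark. Mat.} 22 (1984), 97--108.

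\bibitem{DKPV} B. Dahlberg, C. Kenig, J. Pipher and G. Verchota, Area integral estimates for higher order elliptic equations and systems. \emph{Ann. Inst. Fourier} 47 (1997), 1425--1461.

\bibitem{DGQM} G. David, A. Gloria, S. Qi and S. Mayboroda, Periodic homogenization and harmonic measures. arXiv:2504.17396.

\bibitem{DHM} M. Dindo\v s, S. Hwang and M. Mitrea, The $L^p$ Dirichlet boundary problem for second order elliptic systems with rough coefficients. arXiv:1708.02289.

\bibitem{DP} M. Dindo\v s and J. Pipher, Perturbation theory for solutions to second order elliptic operators with complex coefficients and the $L^p$ Dirichlet problem. arXiv:1805.08614.

\bibitem{FS} C. Fefferman and E. Stein, $H^p$ spaces of several variables. \emph{Acta Math.} 129 (1972), 137--193.

\bibitem{FKP} R. Fefferman, C. Kenig and J. Pipher, The theory of weights and the Dirichlet problem for elliptic equations. \emph{Ann. of Math.} 134 (1991), 65--124.

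\bibitem{G} M. Giaquinta, \emph{Multiple integrals in the calculus of variations and nonlinear elliptic systems}. Princeton University Press, 1983.

\bibitem{HKMP} S. Hofmann, C. Kenig, S. Mayboroda and J. Pipher, Square function/non-tangential maximal function estimates and the Dirichlet problem for non-symmetric elliptic operators. \emph{J. Amer. Math. Soc.} 28 (2015), 483--529.

\bibitem{HMM} S. Hofmann, S. Mayboroda and M. Mourgoglou, Layer potentials and boundary value problems for elliptic equations with complex $L^\infty$ coefficients satisfying the small Carleson measure norm condition. \emph{Adv. Math.} 270 (2015), 480--564.

\bibitem{HR} T. Hyt\"onen and A. Ros\'en, On the Carleson duality. \emph{Ark. Mat.} 51 (2013), 293--313.

\bibitem{JKO} V. Jikov, S. Kozlov and O. Oleinik, \emph{Homogenization of differential operators and integral functionals}. Springer, 1994.

\bibitem{KKPT} C. Kenig, H. Koch, J. Pipher and T. Toro, A new approach to absolute continuity of elliptic measure, with applications to non-symmetric equations. \emph{Adv. Math.} 153 (2000), 231--298.

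\bibitem{KP} C. Kenig and J. Pipher, The Dirichlet problem for elliptic equations with drift terms. \emph{Publ. Mat.} 45 (2001), 199--217.

\bibitem{M} M. Mourgoglou, On the $L^p$-Neumann problem for divergence form elliptic equations in the upper half-space. arXiv:2611.24808.

\bibitem{MPT} M. Mourgoglou, B. Poggi and X. Tolsa, Solvability of the Poisson-Dirichlet problem with interior data in $L^{p'}$-Carleson spaces and its applications to the $L^p$-regularity problem. arXiv:2207.10554.

\bibitem{Sh} Z. Shen, Necessary and sufficient conditions for the solvability of the $L^p$ Dirichlet problem on Lipschitz domains. \emph{Math. Ann.} 336 (2006), 697--725.

\end{thebibliography}

\end{document}
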